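# Symm⁵(GL(2)) inside E₈ over an arbitrary number field

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $F$ be any number field and $\pi$ a cuspidal automorphic representation of $\mathrm{GL}_2(\mathbb A_F)$ which is special at two finite places, with no condition at infinity. We prove that the Satake parameters of $(\mathrm{Symm}^5\pi,\mathrm{Symm}^2\pi,\pi)$, pushed forward by $\mathrm{SL}_6\times \mathrm{SL}_3\times \mathrm{SL}_2\to E_8$, are those of an automorphic representation of the split group $E_8$. Its adjoint $L$-function has the $L$-functions of $\mathrm{Symm}^6\pi$, $\mathrm{Symm}^8\pi$ and $\mathrm{Symm}^{10}\pi$ as factors. We do not obtain automorphy of $\mathrm{Symm}^5\pi$ on $\mathrm{GL}_6$.

## 1 Introduction

Dieulefait [Di] proved automorphy of $\mathrm{Symm}^5(f)$ for eigenforms $f$ of level 1, by linking $f$ through congruences to an icosahedral base case. After the work of Clozel and Thorne [CT], Newton and Thorne [NT1], [NT2] obtained all symmetric powers of classical modular forms and of Hilbert modular forms of regular weight. These proofs go through Galois representations, so they do not reach a general Maass form or a general number field. In that generality the published results stop at $\mathrm{Symm}^4$ ([GJ], [KSh], [Kim]).

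The natural goal is automorphy of $\mathrm{Symm}^5\pi$ on $\mathrm{GL}_6$ for every $\pi$ and every $F$. **This paper falls short of that goal.** We prove a consequence that it would have by functoriality: the fifth symmetric power becomes automorphic after it is embedded in $E_8$.

There are two homomorphisms with finite kernel
$$\xi_5:\mathrm{SL}_5\times \mathrm{SL}_5\to E_8(\mathbb C),\qquad \xi_6:\mathrm{SL}_6\times \mathrm{SL}_3\times \mathrm{SL}_2\to E_8(\mathbb C),$$
whose images are the centralizers of elements of order 5 and 6. The proof has two parts:

1) Base case: the homomorphisms $\xi_5(\mathrm{Symm}^4,\mathrm{Symm}^4)$ and $\xi_6(\mathrm{Symm}^5,\mathrm{Symm}^2,\mathrm{std})$ from $\mathrm{SL}_2$ are conjugate, and the first involves only a lift that Kim has constructed.

2) Transfer: cusp forms on $\mathrm{PGL}_5\times \mathrm{PGL}_5$ can be lifted along $\xi_5$.

The conjugacy in (1) is classical (cf. [So]). Part (2) is a case of endoscopic transfer, and its tools are known. Euler–Poincaré functions were used to simplify the stabilization by Kottwitz [Ko88], and later by Labesse [Lab] and Kret and Shin [KrS]. We do not use the weighted fundamental lemma or any classification of representations of $E_8$.

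The point that needs care is cancellation, since many forms on the endoscopic group might give the same Satake parameters in $E_8$. We choose the test functions so that all of them contribute with the same sign.

Here are the two results. The first is proved in Section 3 and the second in Section 4.

**Theorem 1.1.** *Let $F$ be a number field and $\tau_1,\tau_2$ cuspidal automorphic representations of $\mathrm{PGL}_5(\mathbb A_F)$. Suppose that both are Steinberg at two distinct finite places $w_1,w_2$. Then there is a unitary automorphic representation $\Pi$ of the split group $E_8(\mathbb A_F)$ such that, for almost all $v$,*
$$c(\Pi_v)=\xi_5\big(c(\tau_{1,v}),c(\tau_{2,v})\big).$$

**Theorem 1.2.** *Let $F$ be a number field and $\pi$ a cuspidal automorphic representation of $\mathrm{GL}_2(\mathbb A_F)$ which is special at two finite places. Let $t_v\in \mathrm{SL}_2(\mathbb C)$ be a scalar multiple of $c(\pi_v)$. Then there is a unitary automorphic representation $\Pi$ of $E_8(\mathbb A_F)$ such that, for all $v$ outside a finite set $S$,*
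$$c(\Pi_v)=\xi_6\big(\mathrm{Symm}^5t_v,\ \mathrm{Symm}^2t_v,\ t_v\big).$$
*If $L_k$ is the partial $L$-function of the classes $\mathrm{Symm}^kt_v$, then*
$$L^S(s,\Pi,\mathrm{Ad})=L_{10}^4\,L_8^6\,L_6^{10}\,L_4^{10}\,L_2^{10}.$$

**Remark.** Theorem 1.2 applies, for example, to every Maass newform on $\Gamma_0(N)$ when two primes divide $N$ exactly once. If $\pi$ is special at only one place, it applies to the base change of $\pi$ to any quadratic extension in which that place splits.

**Notation.** We write $c(\cdot)$ for Satake parameters. *Special* means a twist of the Steinberg representation $\mathrm{St}$.

Let $G$ be the split group $E_8$ over $F$, and $H$ the split group whose dual $\hat H$ is the image of $\xi_5$. They have a common split maximal torus $T$, and Weyl groups $W_H\subset W_G$. Dual to $\xi_5$ there is an isogeny $p:H\to \mathrm{PGL}_5\times \mathrm{PGL}_5$ of degree 5. We fix positive roots for $G$, and hence for $H$.

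Orbital integrals and characters are *normalized*, that is, multiplied by the square root of the absolute value of the Weyl discriminant. Transfer factors $\Delta$ are the factors $\Delta_0$ of [LS] for a splitting over $F$, with $\Delta_{IV}$ omitted. They satisfy the product formula, and $\Delta(\gamma,\gamma)=1$ for strongly regular $\gamma\in T(F_v)$.

**Definitions.**

1. A function is *cuspidal* if its orbital integrals vanish at all non-elliptic strongly regular elements.

2. A function $f^H$ is a *transfer* of $f$ if its stable orbital integral at every strongly $G$-regular $\gamma_H$ equals $\sum_\gamma\Delta(\gamma_H,\gamma)O_\gamma(f)$.

## 2 The transfer to E₈: a general description

The proof of Theorem 1.1 consists of the following steps.

1) Pull $\tau_1\boxtimes\tau_2$ back to a cuspidal representation $\Sigma_0$ of $H$.

2) At $w_1,w_2$, choose functions that kill every endoscopic group of $G$ except $H$, including $G$ itself.

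3) At the other bad finite places, choose functions whose transfers have non-negative trace on every irreducible representation.

4) At one auxiliary place, choose functions supported on regular elements.

5) Compare the simple trace formulas of $G$ and $H$.

6) Isolate the Hecke eigenvalues and the infinitesimal character of $\Sigma_0$.

7) Show that the resulting finite sum on $H$ is non-zero.

The Steinberg hypothesis is needed for Step 2. Without it, the contribution of $H$ could be cancelled by the stable part of the trace formula of $G$, whose sign is unknown.

## 3 The seven steps of the transfer

The dual group $E_8(\mathbb C)$ has trivial center and is simply connected, so centralizers of its semisimple elements are connected. Hence every endoscopic group of $G$, over $F$ or over a completion, is split. In both cases the elliptic endoscopic data are indexed by the conjugacy classes of semisimple elements with semisimple centralizer, and they have no outer automorphisms.

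We use freely the existence of transfer, and the fundamental lemma for the spherical Hecke algebra at almost all places ([Sh], [Wa], [Ng], [Ha]). At infinite places a $K$-finite function has a $K$-finite transfer, and transfer commutes with Arthur's multipliers ([MW], Chapter IV).

### 3.1 Step 1

Pull back the cusp forms in $\tau=\tau_1\boxtimes\tau_2$ along $p$. Some of them do not vanish at the identity, so we get a non-zero space of cusp forms on $H$. Let $\Sigma_0$ be an irreducible summand.

Each $\Sigma_{0,v}$ is a constituent of $p^*\tau_v$. It is therefore generic for some Whittaker datum, and it is Steinberg at $w_1$ and $w_2$. For almost all $v$ its Satake parameter is $\xi_5(c(\tau_{1,v}),c(\tau_{2,v}))$.

Fix a finite set of places
$$S=S_\infty\sqcup\{w_1,w_2\}\sqcup S_0\sqcup\{u\}$$
such that $\Sigma_0$ is unramified at the finite place $u$ and outside $S$, and such that the fundamental lemma holds outside $S$.

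### 3.2 Step 2

Let $w\in\{w_1,w_2\}$, and let $f_w^H$ be the Euler–Poincaré function of $H(F_w)$. By [Ko88], §2, its orbital integrals vanish at non-elliptic strongly regular elements and are constant on each elliptic stable class. Its trace on an irreducible representation is the Euler characteristic of the continuous cohomology.

By Casselman's theorem ([BW], Chapter XI), the irreducible unitary representations with cohomology are the pullbacks of
$$\mathrm{St}\boxtimes\mathrm{St},\quad \mathrm{St}\boxtimes1,\quad 1\boxtimes\mathrm{St},\quad 1\boxtimes1.$$
The cohomology is one-dimensional, in degree $8,4,4,0$ respectively.

**Lemma 3.1.**

*(i) The trace of $f_w^H$ on an irreducible unitary representation is 0 or 1, and it is 1 on $\Sigma_{0,w}$.*

*(ii) This trace is 0 on every constituent of a representation induced from a unitary representation of a proper Levi subgroup.*

*(iii) The function $f_w^H$ transfers to zero on every endoscopic group of $H$ defined by a non-central element of $\hat H$.*

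*Proof.* Part (i) holds because the four degrees are even.

A constituent $\sigma$ as in (ii) is a subrepresentation of the induced representation. By Frobenius reciprocity, a proper normalized Jacquet module of $\sigma$ then has a quotient with unitary central character. For the four representations above, that central character is the product over the two factors of $\delta^{1/2}$ or $\delta^{-1/2}$, where $\delta$ is the modulus character. It is not unitary, which proves (ii).

For (iii) only elliptic tori matter. They are anisotropic, so a non-central element of $\hat H$ defines a non-trivial character $\kappa$ on the set of classes in a stable class. The orbital integrals are constant on this set, so their $\kappa$-weighted sum is zero. ∎

Arthur proved ([A96], Proposition 3.5; see also [MW], I.4) that transfer is an isomorphism
$$I_{\rm cusp}(G(F_w))\ \xrightarrow{\ \sim\ }\ \bigoplus_{H'}SI_{\rm cusp}(H'(F_w)).$$
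Here $H'$ runs over the elliptic endoscopic data, and $I_{\rm cusp}$ and $SI_{\rm cusp}$ are the spaces of orbital integrals and stable orbital integrals of cuspidal functions. In general one takes invariants under outer automorphisms on the right, but for $G$ there are none.

So we can fix a cuspidal function $f_w$ on $G(F_w)$ which transfers to $f_w^H$ on $H$ and to zero on every other $H'$, including $H'=G$.

### 3.3 Step 3

**Lemma 3.2.** *For $v\in S_0$ there is a function $f_v$ with a transfer $f_v^H$ such that $\operatorname{tr}\sigma(f_v^H)\ge0$ for every irreducible $\sigma$, and $\operatorname{tr}\Sigma_{0,v}(f_v^H)>0$.*

*Proof.* We first work on the Lie algebras $\mathfrak g$ and $\mathfrak h$ over $F_v$. Fix non-degenerate invariant forms $B$ on them which agree on $\mathrm{Lie}\,T$, and an additive character $\psi$. We use self-dual measures. Let $\mathfrak c_G$ and $\mathfrak c_H$ be the adjoint quotients, and $r:\mathfrak c_H\to\mathfrak c_G$ the natural finite map.

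We need two results:

* The transfer factor $\Delta(X_H,X)$ is constant on matching pairs with $X$ in the Kostant section (Kottwitz, [Ko99], §5).
* Transfer commutes with the Fourier transform, up to a non-zero constant (Waldspurger, [Wa], together with [Ng]).

Let $k:\mathfrak c_G\to\mathfrak g$ be the Kostant section, and $b$ the characteristic function of a compact open neighbourhood of $0$ in $\mathfrak c_G(F_v)$. The map $(g,a)\mapsto\mathrm{Ad}(g)k(a)$ is a submersion. Push forward $\alpha\otimes b$ along it, where $\alpha\in C_c^\infty(G(F_v))$ is non-negative and non-zero. This gives $\phi\in C_c^\infty(\mathfrak g)$. By the Weyl integration formula, its normalized orbital integral is a fixed positive multiple of $b(a)$ on the class of $k(a)$, and zero on the other classes above $a$.

Do the same on $\mathfrak h$ with the compactly supported function $b\circ r$, and sum over representatives of the finitely many $H(F_v)$-classes of Kostant sections. We get a function $\phi^H\ge0$ whose integral over each regular nilpotent orbit is positive. By Kottwitz's theorem it is a transfer of a multiple of $\phi$.

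Put $\phi^H_\lambda(X)=\phi^H(\lambda^2X)$. Transfer factors are invariant under scaling by squares, so $\phi^H_\lambda$ is a transfer. By Waldspurger's theorem, so is $\widehat{\phi^H_\lambda}$. For small $\lambda$, this function and the matching one on $\mathfrak g$ are supported near $0$, where the exponential identifies the transfer factors of the Lie algebra and of the group up to a constant. Hence $f_v^H=\widehat{\phi_\lambda^H}\circ\log$ is a transfer of some $f_v$.

Write $\phi^H=\sum_ic_i1_{X_i+L}$, with $L$ a lattice and $c_i\ge0$. For small $\lambda$, the set $K_\lambda=\exp(\lambda^2L^\perp)$ is a group. Each function
$$\exp Y\mapsto\psi\big(B(\lambda^{-2}X_i,Y)\big)$$
is a character of $K_\lambda$, because the non-linear terms of the Campbell–Hausdorff formula are $O(\lambda^4)$. So $f_v^H$ is a non-negative combination of idempotents, and all its traces are non-negative.

Finally, for small $\lambda$ the local character expansion gives
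$$\operatorname{tr}\Sigma_{0,v}(f_v^H)=\sum_{\mathcal O}c_{\mathcal O}\,|\lambda|^{-\dim\mathcal O}\mu_{\mathcal O}(\phi^H),$$
a sum over nilpotent orbits. For regular $\mathcal O$, the coefficient $c_{\mathcal O}$ is, up to a positive normalization, the dimension of a space of Whittaker functionals ([MW87], [Va]). Since $\Sigma_{0,v}$ is generic, the leading term is positive as $\lambda\to0$. ∎

### 3.4 Step 4

Let $T_0=T(\mathcal O_u)$, and let $T^{+}$ be the semigroup of $t\in T(F_u)$ with $|\alpha(t)|<1$ for all positive roots $\alpha$ of $G$. It generates $T(F_u)$.

For $t\in T^+$, the compact open set $W_G\cdot tT_0$ consists of strongly $G$-regular elements. So there are functions $f_{u,t}$ on $G(F_u)$ and $f^H_{u,t}$ on $H(F_u)$, supported on the conjugates of this set, whose normalized orbital integrals equal $\mathrm{vol}(T_0)^{-1}$ on it. For elements of $T$, stable conjugacy is conjugacy and $\Delta=1$. Hence $f^H_{u,t}$ is a transfer of $f_{u,t}$.

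Let $W^H$ be the set of $x\in W_G$ which send the positive chamber of $G$ into that of $H$. By Casselman's theorem [Ca], the normalized character of a representation $\sigma$ of $H(F_u)$ agrees on $x(t)T_0$ with the character of its normalized Jacquet module $J(\sigma)$ for the Borel subgroup. The Weyl integration formula gives
$$\operatorname{tr}\sigma(f_{u,t}^H)=\sum_{x\in W^H}\operatorname{tr}\big(x(t)\mid J(\sigma)^{T_0}\big)=\sum_\chi n(\sigma,\chi)\,\chi(t).\tag{1}$$
Here $\chi$ runs over the unramified characters of $T(F_u)$, and the $n(\sigma,\chi)$ are non-negative integers. Some $n(\sigma,\chi)$ is non-zero exactly when $\sigma$ has an Iwahori-fixed vector.

Fix $\chi_0$ with $n(\Sigma_{0,u},\chi_0)>0$.

### 3.5 Step 5

Let $f$ be a test function on $G(\mathbb A_F)$ with the components just chosen, any $K$-finite component $f_\infty$, and any spherical component outside $S$. Let $f^H$ be the corresponding transfer. Both functions are cuspidal at two places, and supported on strongly $G$-regular elements at $u$.

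Arthur's simple trace formula ([A88], Theorem 7.1) therefore reads
$$T^G_e(f)=\sum_\Pi a(\Pi)\operatorname{tr}\Pi(f),$$
and similarly for $H$. Here $T_e$ is the sum of the strongly regular elliptic terms. The $\Pi$ are constituents of representations unitarily induced from the discrete spectra of Levi subgroups, so they are unitary and automorphic. The sum converges absolutely by Müller's theorem [Mü]. For $H$, Lemma 3.1(ii) removes the terms coming from proper Levi subgroups.

The stabilization of the strongly regular elliptic terms ([La]; [KS], §6.4) is the identity
$$T^G_e(f)=\sum_{H'}\iota(G,H')\,ST_e^{H'}(f^{H'}),$$
with constants $\iota(G,H')>0$. By the choice of $f_{w_1}$, only $H'=H$ contributes. The same identity for $H$, together with Lemma 3.1(iii), gives $T_e^H(f^H)=ST_e^H(f^H)$. Therefore
$$\sum_\Pi a(\Pi)\operatorname{tr}\Pi(f)=\iota(G,H)\sum_\Sigma m(\Sigma)\operatorname{tr}\Sigma(f^H),\tag{2}$$
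where $m(\Sigma)$ is the multiplicity of $\Sigma$ in the discrete spectrum of $H$.

### 3.6 Step 6

To each representation in (2), attach the point $x$ made of its infinitesimal character and its Satake parameters outside $S$. On both sides we take these modulo the Weyl group of $G$. Let $x_0$ be the point attached to $\Sigma_0$.

**Lemma 3.3.** *Identity (2) remains true when both sums are restricted to the representations with $x=x_0$.*

*Proof.* Fix $f$. Let $d_x$ be the difference between the parts of the two sides belonging to $x$, so that $\sum_x|d_x|<\infty$.

Act on $f$ by spherical Hecke operators outside $S$ and by multipliers at infinity. We get $\sum_xd_x\Phi(x)=0$ for all $\Phi$ in an algebra of functions which contains $1$ and separates points. The representations that contribute are unitary, and each contains one of finitely many $K$-types. So on the support of $d$ these functions are bounded, and the algebra is closed under complex conjugation.

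Given a finite set $Y$ of points other than $x_0$, choose $\Phi_1,\dots,\Phi_m$ separating them from $x_0$. For $C$ large, the function
$$\Phi=1-C^{-1}\sum_i|\Phi_i-\Phi_i(x_0)|^2$$
takes values in $[0,1]$, equals $1$ at $x_0$, and is less than $1$ on $Y$. Using $\Phi^N$ and letting $N\to\infty$, we obtain
$$|d_{x_0}|\le\sum_{x\notin Y\cup\{x_0\}}|d_x|.$$
The right side can be made arbitrarily small, so $d_{x_0}=0$. ∎

### 3.7 Step 7

We need one fact at infinity.

**Lemma 3.4.** *Let $\sigma$ be an irreducible admissible representation of $H(F_\infty)$, with normalized character $\Theta_\sigma$. As $\gamma\to1$ through regular elements of $T(F_\infty)$, the value $\Theta_\sigma(\gamma)$ tends to $|W_H|^{|S_\infty|}$ if $\sigma$ is generic, and to $0$ otherwise.*

*Proof.* We work at one place. If it is real, then $H(\mathbb R)=\mathrm{PGL}_5(\mathbb R)^2$, because $p$ has odd degree. The standard modules are then induced from characters and from discrete series of $\mathrm{GL}_2(\mathbb R)$. If the place is complex, they are the principal series.

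The normalized character of a discrete series of $\mathrm{GL}_2(\mathbb R)$ tends to $2$ at the identity of the split torus. By the formula for induced characters, the limit is therefore $|W_H|$ for every standard module. Each standard module has exactly one generic constituent ([Kos], [Vo]), and the standard modules form a basis of the Grothendieck group. The lemma follows by linearity. ∎

Suppose now that no $\Pi$ with $a(\Pi)\ne0$ has $x=x_0$. By Lemma 3.3,
$$\sum_{\Sigma\,:\,x=x_0}m(\Sigma)\,e(\Sigma)\,\operatorname{tr}\Sigma_u(f^H_{u,t})\,\operatorname{tr}\Sigma_\infty(f_\infty^H)=0\tag{3}$$
for all $t\in T^+$ and all $K$-finite $f_\infty$. Here $e(\Sigma)$ is the product of the traces at $w_1$, $w_2$ and the places of $S_0$. By Lemmas 3.1 and 3.2, $e(\Sigma)\ge0$ and $e(\Sigma_0)>0$.

The $\Sigma$ that contribute have vectors fixed by one compact open subgroup, independent of $t$ and $f_\infty$. Their infinitesimal characters lie in a finite set. By Harish-Chandra's finiteness theorem, there are only finitely many of them.

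Insert (1) in (3). Distinct characters of $T(F_u)$ are linearly independent on $T^+$, so the coefficient of $\chi_0$ vanishes. Thus the distribution
$$D=\sum_{\Sigma\,:\,x=x_0}m(\Sigma)\,e(\Sigma)\,n(\Sigma_u,\chi_0)\operatorname{tr}\Sigma_\infty$$
satisfies $D(f_\infty^H)=0$ for all $K$-finite $f_\infty$. All its coefficients are non-negative, and the generic representation $\Sigma_{0,\infty}$ has a positive one.

For strongly regular elements of $H(F_\infty)$, stable conjugacy is conjugacy. This is clear at complex places. At real places, the maximal tori of $\mathrm{PGL}_5$ have trivial $H^1$, and an isogeny of odd degree does not change $H^1$. So by the Weyl integration formula, $f_\infty\mapsto D(f_\infty^H)$ is integration against a locally integrable class function on $G(F_\infty)$, with normalized values
$$\gamma\longmapsto\sum_{\gamma_H}\Delta(\gamma_H,\gamma)\,\Theta_D(\gamma_H).$$

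Since $K$-finite functions are dense, this function vanishes on the strongly regular set. On $T(F_\infty)$ the transfer factors are $1$, so
$$\sum_y\Theta_D(y\gamma)=0,$$
where $y$ runs over $(W_H\backslash W_G)^{S_\infty}$. By Lemma 3.4, every term tends to the same positive number as $\gamma\to1$. This is a contradiction.

Hence some $\Pi$ with $a(\Pi)\neq0$ has $x=x_0$, and Theorem 1.1 is proved. ∎

## 4 The base case and the application to Symm⁵(GL(2))

Write $[k]$ for $\mathrm{Symm}^k$ of the standard representation of $\mathrm{SL}_2(\mathbb C)$. Put
$$\varphi_5=\xi_5([4],[4]),\qquad\varphi_6=\xi_6([5],[2],[1]).$$

**Lemma 4.1.** *The homomorphisms $\varphi_5$ and $\varphi_6$ are conjugate in $E_8(\mathbb C)$ and trivial on $-1$. Under either of them,*
$$\mathfrak e_8=4\,[10]+6\,[8]+10\,[6]+10\,[4]+10\,[2].$$

*Proof.* Since all the $[k]$ are self-dual, we need not distinguish a representation from its dual.

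Under $\mathrm{SL}_5\times \mathrm{SL}_5$, the algebra $\mathfrak e_8$ is the sum of the two adjoint representations and four pieces of the form $\mathrm{std}\otimes\Lambda^2$. Under $\varphi_5$ they become
$$2\big([8]+[6]+[4]+[2]\big)+4\,[4]\otimes\big([6]+[2]\big).$$

Under $\mathrm{SL}_6\times \mathrm{SL}_3\times \mathrm{SL}_2$, it is the sum of the three adjoint representations, one copy of $(20,1,2)$, two of $(15,3,1)$ and two of $(6,3,2)$. Under $\varphi_6$ they become
$$\big([10]+[8]+[6]+2[4]+3[2]\big)+\big([9]+[5]+[3]\big)\otimes[1]+2\big([8]+[4]+[0]\big)\otimes[2]+2\,[5]\otimes[2]\otimes[1].$$

By the Clebsch–Gordan rule, both sums equal the one in the statement. Only even powers occur, so $-1$ maps to the center of $E_8(\mathbb C)$, which is trivial.

There are 40 summands, so both homomorphisms correspond to nilpotent orbits of dimension 208. The only such orbit is $E_8(a_7)$ ([CM], §8.4). By the Jacobson–Morozov–Kostant theorem, the two homomorphisms are conjugate. ∎

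Now let $\pi$ be as in Theorem 1.2, with central character $\omega$. By Kim's theorem [Kim], $\tau=\mathrm{Symm}^4\pi\otimes\omega^{-2}$ is an isobaric automorphic representation of $\mathrm{GL}_5(\mathbb A_F)$. It has trivial central character, and it is compatible with the local Langlands correspondence (see also [He]).

At the two special places, $\tau$ is the Steinberg representation. Having a square-integrable component, it is cuspidal. Theorem 1.1 with $\tau_1=\tau_2=\tau$ gives $\Pi$ with $c(\Pi_v)=\varphi_5(t_v)$ for almost all $v$. By Lemma 4.1 this is the class of $\varphi_6(t_v)$, and the same lemma gives the factorization of the adjoint $L$-function. Theorem 1.2 follows. ∎

## 5 Final Comments

We indicate what separates Theorem 1.2 from automorphy on $\mathrm{GL}_6$. Nothing in this section is claimed as a theorem.

The centralizer of $\varphi_5(\mathrm{SL}_2)$ in $E_8(\mathbb C)$ is the symmetric group $S_5$. Its elements of order 5 and 6 have the images of $\xi_5$ and $\xi_6$ as their centralizers. For $s\in S_5$, let $c(s)$ be the stable multiplicity of the parameter of $\pi$ on the endoscopic group attached to $s$.

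The expected local character identities would make $c$ a character of $S_5$. Kim's theorem corresponds to $c(s)=1$ for $s$ of order 5, and automorphy of $\mathrm{Symm}^5\pi$ corresponds to $c(s)=1$ for $s$ of order 6. Stable multiplicity one on $E_8$, that is $c(1)=1$, would lead from the first to the second.

Integrality alone would not. The class function equal to 96 at the identity, 1 on the 5-cycles and 0 elsewhere is also a character of $S_5$. So the main missing ingredient on this route is an upper bound for multiplicities on $E_8$, which we have not been able to prove.
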